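\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=3.2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\phantom{1}\hfill\rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dH}{\,d\mathcal{H}^{n-1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1:}}

\begin{document}

\title{The Second Variation and the Number of Convex Solutions of Bernoulli's Interior Free-Boundary Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
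We find all critical points with convex zero set of the functional
\[
u\mapsto\int_\Omega\big(|\nabla u|^2+\lambda^2\chi_{\{u>0\}}\big)\,dx,\qquad u=1\text{ on }\partial\Omega,
\]
in an arbitrary bounded convex domain $\Omega\subset\R^n$, $n\ge3$. There are exactly two, one, or none, according as $\lambda$ is above, at, or below the Bernoulli constant of $\Omega$. For convex solutions, this answers a question of Flucher and Rumpf. The main step is a sharp lower bound for the second variation. It implies that every convex critical point has Morse index at most one and is strictly stable under volume preserving variations. The bound comes from an inequality of Alexandrov--Fenchel type for $(n-1)$-convex functions that need not be convex or positive.
\end{abstract}

\section{Introduction}

In this paper we use the second variation to classify the critical points with convex zero set of the functional of Alt and Caffarelli \cite{AC},
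\begin{equation}\label{F}
\mathcal F(u):=\int_\Omega\big(|\nabla u|^2+\lambda^2\chi_{\{u>0\}}\big)\,dx,\qquad u-1\in H^1_0(\Omega).
\end{equation}
Throughout, $n\ge3$, the set $\Omega\subset\R^n$ is bounded, open, and convex, and $\lambda>0$. No regularity of $\partial\Omega$ is assumed. With $K:=\{u=0\}$, the Euler--Lagrange equations of \eqref{F} form Bernoulli's interior problem
\begin{equation}\label{EL}
\begin{cases}
\Delta u=0&\text{in }D:=\Omega\setminus K,\\
u=0,\quad|\nabla u|=\lambda&\text{on }\partial K,\\
u=1&\text{on }\partial\Omega.
\end{cases}
\end{equation}
We call $(K,\lambda)$ a \emph{solution} if $K\subset\Omega$ is the compact closure of a nonempty smooth open set, $D$ is connected, and \eqref{EL} holds for some $u\in C(\overline\Omega)$. It is a \emph{convex solution} if $K$ is convex. For convex $K$ smoothness is not a restriction, since Lipschitz free boundaries are analytic \cite{Ca,DS,KN}.

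If $\Omega$ is a ball of radius $R$, the concentric ball of radius $r$ is a solution with $\lambda=(n-2)/(r-r^{n-1}R^{2-n})$. This gives two solutions for $\lambda$ above a threshold, one at the threshold, and none below it. In the terminology of Beurling \cite{Be}, the larger solution is elliptic and the smaller one is hyperbolic. The question whether every convex domain behaves in this way goes back to Flucher and Rumpf \cite{FR}; see also \cite{CT,HO}.

The elliptic solutions can be reached by comparison arguments, and they are well understood. After work of Acker \cite{Ac}, Henrot and Shahgholian \cite{HS} proved that a convex solution exists if and only if $\lambda$ is at least a number $\Lambda(\Omega)$, the Bernoulli constant. Cardaliaguet and Tahraoui \cite{CT} constructed an elliptic family of convex solutions and proved uniqueness for $\lambda=\Lambda(\Omega)$; see also Bianchini and Salani \cite{BS}. Hyperbolic solutions are unstable, and comparison does not apply to them. Henrot and Onodera \cite{HO} constructed local families of such solutions by a parabolic implicit function theorem. We know of no domain in dimension $n\ge3$, other than the ball, for which the number of convex solutions had been found for all $\lambda$.

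What is missing is information on the second variation. Let $\nu$ be the outer unit normal to $K$, and let $H$ be the sum of the principal curvatures of $\partial K$, positive for balls. Up to a positive factor, the second variation of $\mathcal F$ at a solution is
\begin{equation}\label{Q}
\Q(\varphi):=\int_D|\nabla\varphi|^2\,dx-\int_{\partial K}H\varphi^2\dH,\qquad
\varphi\in X:=\{\varphi\in H^1(D):\varphi=0\text{ on }\partial\Omega\}.
\end{equation}
This form is the basis of the classification of minimizing cones; see \cite{CJK} and the survey \cite{Fe}. Fonseca, Leoni, and Mora \cite{FLM} computed it in the plane, with a variable weight, and proved that its strict positivity implies local minimality. They verified positivity for variations confined to a thin neighborhood of the free boundary. Here we determine the signature of $\Q$ on the whole domain, for every convex solution. Our first result is the resulting classification.

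\begin{theorem}\label{main}
For every $m\in(0,|\Omega|)$ there is exactly one convex solution $(K(m),\lambda(m))$ with $|K(m)|=m$. These solutions form a $C^1$ curve, and $\lambda(m)\to\infty$ as $m\to0$ and as $m\to|\Omega|$. There is $m_*\in(0,|\Omega|)$ such that:
\begin{itemize}
\item[(i)] for $m<m_*$ we have $\lambda'(m)<0$, and $\Q$ is nondegenerate with Morse index one;
\item[(ii)] for $m=m_*$ the form $\Q$ is nonnegative, with a one-dimensional kernel;
\item[(iii)] for $m>m_*$ we have $\lambda'(m)>0$, and $\Q$ is positive definite.
\end{itemize}
In particular, with $\Lambda:=\lambda(m_*)$, problem \eqref{EL} has exactly two convex solutions if $\lambda>\Lambda$, exactly one if $\lambda=\Lambda$, and none if $\lambda<\Lambda$.
\end{theorem}

Theorem~\ref{main} rests on the following inequality.

\begin{theorem}\label{second}
Let $(K,\lambda)$ be a convex solution. Then
\begin{equation}\label{poincare}
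\int_{\partial K}H\varphi^2\dH\le\int_D|\nabla\varphi|^2\,dx+\frac1{n|K|}\Big(\int_{\partial K}\varphi\dH\Big)^2
\qquad\text{for every }\varphi\in X.
\end{equation}
Moreover, every two-dimensional subspace of $X$ contains a function with $\Q(\varphi)>0$, and $\Q(\varphi)>0$ for every $\varphi\in X\setminus\{0\}$ with $\int_{\partial K}\varphi\dH=0$.
\end{theorem}

The constant in \eqref{poincare} is sharp. This is seen by taking concentric balls, $\varphi=|x|^{2-n}-R^{2-n}$, and $R\to\infty$.

The last result concerns solutions that are not assumed to be convex. For $\lambda\ge\Lambda$ let $K^+_\lambda$ be the convex solution with constant $\lambda$ and volume at least $m_*$.

\begin{theorem}\label{stable}
Let $(K,\lambda)$ be any solution. Then $\lambda\ge\Lambda$ and $K\subset K_\lambda^+$. If $\lambda=\Lambda$, or if $\Q\ge0$ on $X$, then $K=K^+_\lambda$.
\end{theorem}

The assertions of Theorem~\ref{stable} that do not involve $\Q$ are essentially contained in \cite{HS,CT}. We stress what is left open: we do not exclude nonconvex solutions for $\lambda>\Lambda$. By Theorem~\ref{stable}, any such solution is unstable.

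We now describe the proof of Theorem~\ref{second}. The Legendre transform $v$ of $u$ is an $(n-1)$-convex function on the unit ball with a linear boundary condition. In these variables $\Q$ is a mixed Hessian integral, and the bound on its index is an inequality of Alexandrov--Fenchel type. The known proofs of such inequalities by Bochner formulas, as in \cite{GMTZ,SvH}, need a positive support function. Our $v$ changes sign, so they do not apply.

We therefore extend $v$ to one more variable, as an envelope of paraboloids. The Hessian of the extension is $(n-1)$-convex on every hyperplane, although in general it is not $n$-convex. This weaker property is enough for a pointwise Lorentzian inequality, which we integrate over a half ball.

Several ingredients have close precedents. The derivation of Brunn--Minkowski type Poincar\'e inequalities \cite{Co} from an interior elliptic problem appears in Kolesnikov and Milman \cite{KM}. Hodge index theorems inside G\aa rding cones were proved by Xiao \cite{Xi}. Our condition on hyperplanes is a form of the subsolution condition of Sz\'ekelyhidi \cite{Sz}. Envelope arguments for elliptic inequalities go back to Alvarez, Lasry, and Lions \cite{ALL}. Finally, Theorem~\ref{main} has an analogue for minimal annuli in $\R^3$, due to Meeks and White \cite{MW}.

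In Section~\ref{s2} we write the second variation in hodograph variables and state the index theorem. The extension is constructed in Section~\ref{s3}. Theorem~\ref{second} is proved in Section~\ref{s4}, and Theorems~\ref{main} and~\ref{stable} in Section~\ref{s5}. The Appendix shows that convex free boundaries have positive curvature.

\section{The Second Variation}\label{s2}

For $g$ on $\partial K$ let $\tilde g\in X$ be its harmonic extension, and set
\[
\LL g:=-\partial_\nu\tilde g-Hg.
\]
Then $\Q(\tilde g)=\int_{\partial K}g\,\LL g\dH$, and $\Q(\tilde g+\psi)=\Q(\tilde g)+\int_D|\nabla\psi|^2dx$ for $\psi\in H^1_0(D)$. The operator $\LL$ is self-adjoint on $L^2(\partial K)$, with eigenvalues $\gamma_1<\gamma_2\le\dots$ and a positive first eigenfunction. Differentiating the boundary conditions in \eqref{EL} along $\partial K$ gives
\begin{equation}\label{bdry}
D^2u\,\nu=-\lambda H\nu,\qquad D^2u\,e=\lambda\kappa e\qquad\text{on }\partial K,
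\end{equation}
where $e$ is a principal direction with curvature $\kappa$.

\begin{proposition}\label{curv}
Let $(K,\lambda)$ be a convex solution. Then $\nabla u\ne0$ in $D\cup\partial K$. For every $0\le t<1$ the set $K_t:=\{u\le t\}$ is convex, and its boundary has positive principal curvatures.
\end{proposition}

For $t>0$ this is a theorem of Lewis \cite{Le}. The case $t=0$ is proved in the Appendix.

It follows that $D^2u$ has $n-1$ positive eigenvalues and one negative eigenvalue. Let $h(\cdot,t)$ be the support function of $K_t$, and let $x(\theta,t)$ be the point of $\partial K_t$ with normal $\theta$. Put $\rho(\theta,t):=|\nabla u(x(\theta,t))|=1/\partial_th(\theta,t)$. Differentiating $\nabla u(x(\theta,t))=\rho\theta$ in $t$, we find
\begin{equation}\label{rho}
\partial_t\rho=\frac{1}{\rho\,(D^2u)^{-1}\theta\cdot\theta}=\frac{\det D^2u}{\rho\det(D^2u|_{\theta^\perp})}<0.
\end{equation}
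Here and below, $A|_E$ is the restriction of the quadratic form $A$ to the subspace $E$. In particular $|\nabla u|<\lambda$ in $D$, and $h(\theta,\cdot)$ is convex.

We recall some facts on the elementary symmetric functions $\sigma_k(A)$ of the eigenvalues of a symmetric $d\times d$ matrix; see \cite{Ga,CNS,Re}. Let $T_k(A):=\partial\sigma_{k+1}/\partial A$ and $\Gamma_k^d:=\{\sigma_1>0,\dots,\sigma_k>0\}$.
\begin{itemize}
\item[(a)] $\Gamma^d_k$ is a convex cone, stable under the addition of nonnegative matrices. On it, $\sigma_k^{1/k}$ is concave and nondecreasing, and the polarization of $\sigma_k$ is nonnegative.
\item[(b)] $T_k(A)e\cdot e=\sigma_k(A|_{e^\perp})$ for $|e|=1$. If $A\in\Gamma_k^d$, then $A|_{e^\perp}\in\Gamma^{d-1}_{k-1}$.
\item[(c)] $T_k(D^2f)$ is divergence free for smooth $f$.
\end{itemize}
We write $\Gamma$ for the closure of $\Gamma^n_{n-1}$. On the unit ball of $\R^n$ or of $\R^{n+1}$ we shall use the boundary condition
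\begin{equation}\label{S}
z\cdot\nabla f(z)=f(z)\qquad\text{for }|z|=1.
\end{equation}
It is satisfied by linear functions and by $q(z):=(1+|z|^2)/2$. If $f$ satisfies \eqref{S}, tangential differentiation shows that at each point of the unit sphere $z$ is an eigenvector of $D^2f(z)$, hence of $T_k(D^2f(z))$.

Let $B$ be the unit ball of $\R^n$, with variable $\xi$. Let $\A$ be the space of functions in $C^\infty(\overline B)$ that satisfy \eqref{S}, and let $\A_+:=\{v\in\A:D^2v\in\Gamma\}$. Note that $\A$ is dense in $H^1(B)$. For $v\in\A$ define
\begin{equation}\label{Qv}
\Q_v(\varphi):=\int_BT_{n-2}(D^2v)\nabla\varphi\cdot\nabla\varphi\,d\xi-\int_{\partial B}\big(T_{n-2}(D^2v)\xi\cdot\xi\big)\varphi^2\dH .
\end{equation}
We use the same symbol for the associated bilinear form. Integration by parts gives, for $\psi\in\A$ and $\varphi\in H^1(B)$,
\begin{equation}\label{parts}
\Q_v(\psi,\varphi)=-\int_B\varphi\;T_{n-2}(D^2v):D^2\psi\,d\xi.
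\end{equation}

The form $\Q$ is a special case of \eqref{Qv}. Consider a convex solution, and dilate $\Omega$ so that $\lambda=1$. For $0<s<1$ let $Z_s:=\{r\theta:0\le r\le\rho(\theta,s)\}$. By \eqref{rho}, the map $x\mapsto\xi=\nabla u(x)$ is a diffeomorphism from $\overline{K_s\setminus K}$ onto $\overline{B\setminus Z_s}$. Define
\begin{equation}\label{vs}
v_s(\xi):=\begin{cases}x\cdot\xi-u(x)&\text{if }\xi=\nabla u(x)\in\overline B\setminus Z_s,\\ h(\xi,s)-s&\text{if }\xi\in Z_s.\end{cases}
\end{equation}

\begin{lemma}\label{hodo}
The function $v_s$ satisfies \eqref{S}, belongs to $W^{2,n-1}(B)\cap C^{1,1}_{\rm loc}(\overline B\setminus\{0\})$, and $D^2v_s\in\Gamma$ a.e. Outside $Z_s$ it is smooth, with $\sigma_{n-1}(D^2v_s)=0$ and $T_{n-2}(D^2v_s)>0$. The substitution $\xi=\nabla u(x)$ turns the part of $\Q_{v_s}(\varphi)$ that comes from $\overline B\setminus Z_s$ into
\[
\int_{K_s\setminus K}|\nabla_x\varphi|^2dx-\int_{\partial K}H\varphi^2\dH.
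\]
\end{lemma}

\begin{proof}
The two expressions in \eqref{vs} have the same value and the same gradient $x$ on $\partial Z_s$. In $Z_s$ the Hessian is nonnegative and of size $O(1/|\xi|)$.

Outside $Z_s$ we have $\xi\cdot\nabla v_s-v_s=u$, which gives \eqref{S}, and $W:=D^2v_s=(D^2u)^{-1}$. Hence $\sigma_{n-1}(W)=\det W\,\Delta u=0$. Since $W$ has only one negative eigenvalue, $\sigma_{n-1}(W+tI)=\det(W+tI)\tr(W+tI)^{-1}$ is positive for all $t>0$. So $W\in\Gamma$. Moreover,
\[
T_{n-2}(W)=\sigma_{n-1}(W)W^{-1}-\det W\;W^{-2}=|\det W|\,(D^2u)^2,
\]
which identifies the interior integral. By \eqref{bdry}, on $\partial B$ the number $T_{n-2}(W)\xi\cdot\xi$ equals $H$ divided by the Gauss curvature of $\partial K$. This identifies the boundary integral.
\end{proof}

We say that a quadratic form has \emph{index at most one} if it is not negative definite on any two-dimensional subspace. This property is preserved under pointwise limits of forms. For continuous forms it also passes from a dense subspace to the whole space.

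Fix a ball $U=B_\varrho(\xi_*)$ with $B_{4\varrho}(\xi_*)\subset B$. Let $\|\varphi\|_U$ be the distance in $L^2(U)$ from $\varphi$ to the affine functions. The core of the paper is the next theorem, which is proved in Section~\ref{s4}.

\begin{theorem}\label{index}
Let $v\in\A_+$ and $M>0$ satisfy
\begin{equation}\label{M}
|v|\le M\text{ in }B,\qquad |D^2v|\le M\ \text{ and }\ T_{n-2}(D^2v)\ge M^{-1}I\ \text{ in }B_{3\varrho}(\xi_*).
\end{equation}
Then the form $\Q_v-c_0\|\cdot\|_U^2$ has index at most one on $H^1(B)$, where $c_0>0$ depends only on $n$, $\varrho$, and $M$.
\end{theorem}

We shall need a continuity property of Chern--Levine--Nirenberg type \cite{CLN}.

\begin{lemma}\label{cont}
If $v_j,v\in\A_+$ and $v_j\to v$ uniformly, then $\Q_{v_j}(\varphi)\to\Q_v(\varphi)$ for every $\varphi\in\A$.
\end{lemma}

\begin{proof}
For $f_i\in\A$ let
\[
V(f_0,\dots,f_{n-1}):=\int_Bf_0\,\sigma_{n-1}(D^2f_1,\dots,D^2f_{n-1})\,d\xi,
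\]
where $\sigma_{n-1}$ is polarized. By \eqref{parts} and polarization in $v$, the form $V$ is symmetric, and $\Q_v(\varphi)=-(n-1)V(\varphi,\varphi,v,\dots,v)$.

Let $f_1,\dots,f_{n-1}\in\A_+$. Since $q\ge1/2$, fact (a) gives
\[
|V(f_0,f_1,\dots)|\le2\|f_0\|_\infty V(q,f_1,\dots)=2\|f_0\|_\infty V(f_1,q,\dots).
\]
Iterating, we get $|V(f_0,\dots,f_{n-1})|\le C\prod_i\|f_i\|_\infty$. Now write $\varphi=(\varphi+tq)-tq$, with $t$ so large that $\varphi+tq\in\A_+$. Replace $v$ by $v_j$ in one entry at a time, and use the estimate with $f_0=v_j-v$.
\end{proof}

\section{Construction of the Extension $\hat v$}\label{s3}

We write points of $\R^{n+1}$ as $z=(\xi,\tau)$, identify $\xi$ with $(\xi,0)$, and denote the unit ball by $\widehat B$. Let $\C$ be the closed convex cone of symmetric $(n+1)\times(n+1)$ matrices $A$ such that $A|_E\in\Gamma$ for every hyperplane $E$. For $A$ in $\Gamma$ or in $\C$ set
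\[
\omega(A):=\min\big\{\sigma_{n-2}(A|_F)^{1/(n-2)}:\ \dim F=n-1\big\}.
\]
By (a) and (b), $\omega$ is nonnegative, concave, and nondecreasing. For $A\in\Gamma$, the number $\omega(A)^{n-2}$ is the least eigenvalue of $T_{n-2}(A)$.

\begin{proposition}\label{ext}
Let $v$ be as in Theorem~\ref{index}. There is $\hat v\in C^{1,1}_{\rm loc}(\R^{n+1})$, even in $\tau$, such that:
\begin{itemize}
\item[(i)] $\hat v=v$ on $\overline B$, and $\hat v$ satisfies \eqref{S} on $\partial\widehat B$;
\item[(ii)] $D^2\hat v\in\C$ a.e.;
\item[(iii)] $|D^2\hat v|\le C_1$ and $\omega(D^2\hat v)\ge1/C_1$ a.e.\ in $B_{2\varrho}(\xi_*)\times(-\varrho/2,\varrho/2)$, where $C_1=C_1(n,\varrho,M)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\mathcal P$ be the space of polynomials
\[
p(z)=c\,q(z)+a\cdot\xi-b,\qquad a\in\R^n,\quad b=b(p)\in\R,\quad c=c(p)\in\R .
\]
They satisfy
\begin{equation}\label{pid}
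p-z\cdot\nabla p=\tfrac c2(1-|z|^2)-b,\qquad |\nabla p|^2-2cp\ \text{ is constant}.
\end{equation}
Call $p$ \emph{admissible} if $b(p)\ge0$ and $p\ge v$ on $\overline B$. For $\tau\ne0$ define
\[
\hat v(z):=\inf\{p(z):p\text{ admissible}\}.
\]

\step{1} \emph{Contact points.} Extend $v$ to $\R^n$ by $v(\xi):=|\xi|^2v(\xi/|\xi|^2)$ for $|\xi|>1$. The quotient $v/q$ is then invariant under inversion, and by \eqref{S} its normal derivative vanishes on $\partial B$. Hence $v\in C^2(\R^n)$. Since $p(\xi)=|\xi|^2p(\xi/|\xi|^2)+b(|\xi|^2-1)$, every admissible $p$ lies above $v$ on all of $\R^n$. So at a contact point $\xi\in\overline B$, where $p(\xi)=v(\xi)$, we have
\begin{equation}\label{contact}
\nabla p=\nabla v,\qquad D^2v\le cI,\qquad b=\tfrac c2(1-|\xi|^2)-(v-\xi\cdot\nabla v).
\end{equation}
In particular $c\ge0$, and $b=0$ if $|\xi|=1$.

Fix $C_0$ such that $D^2v\le C_0I$ and $|v-\xi\cdot\nabla v|\le\frac{C_0}2(1-|\xi|^2)$ in $\overline B$. Then the element of $\mathcal P$ with $c=C_0$ that is tangent to $v$ at a given point of $\overline B$ is admissible.

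\step{2} \emph{The optimal polynomial.} Fix $z_0=(\xi_0,\tau_0)$ with $\tau_0\neq0$. An admissible $p$ satisfies
\begin{equation}\label{coer}
c\ge2v(0)+2b,\qquad p(z_0)\ge v(\xi_0)+c\tau_0^2/2.
\end{equation}
An upper bound on $p(z_0)$ therefore bounds $c$ and $b$, and then $a$, locally uniformly in $z_0$. So the infimum is attained at some $p_0$.

Adding $q-1/4$ makes all the constraints strict, so the Lagrange multiplier rule applies. With Carath\'eodory's theorem, it gives finitely many contact points $\xi_i\in\overline B$ of $p_0$, weights $\theta_i>0$, and $\beta\ge0$ such that $\beta\,b(p_0)=0$ and
\begin{equation}\label{KKT}
p(z_0)=\sum_i\theta_i\,p(\xi_i)+\beta\,b(p)\qquad\text{for every }p\in\mathcal P.
\end{equation}
Taking $p=1$ we find $\Theta:=\sum_i\theta_i=1+\beta\ge1$. We draw three conclusions from \eqref{KKT}.

First, $p_0$ is unique. Indeed, by \eqref{KKT} another minimizer also touches $v$ at $\xi_1$. By \eqref{contact} it differs from $p_0$ by a multiple of $|z-\xi_1|^2$, and this difference vanishes at $z_0\ne\xi_1$. Consequently $p_0$ depends continuously on $z_0$.

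Second, $0\le c(p_0)\le C_0$. If $c(p_0)>C_0$, then $p_0-v$ is strictly convex in $\overline B$, so $\xi_1$ is the only contact point. With $p=|z-\xi_1|^2$, identity \eqref{KKT} reads $|z_0-\xi_1|^2=\beta(1-|\xi_1|^2)$. Hence $\beta>0$ and $|\xi_1|<1$. The first inequality gives $b(p_0)=0$. The second gives $b(p_0)>0$ by \eqref{contact}, a contradiction.

Third, $b(p_0)=0$ if $|z_0|=1$. With $p=1-|z|^2$, identity \eqref{KKT} reads $\sum_i\theta_i(1-|\xi_i|^2)=2\beta$. So either $\beta>0$ or $|\xi_1|=1$, and in both cases $b(p_0)=0$.

\step{3} \emph{A second order lower bound.} Let
\[
\mathcal V:=\{p\in\mathcal P:\ p(\xi_i)=0\text{ for all }i,\ \ \beta\,b(p)=0\}.
\]
If $p\in\mathcal V$, then $p(z_0)=0$ by \eqref{KKT}. Hence $|\nabla p(z_0)|=|\nabla p(\xi_i)|$ by \eqref{pid}. Thus $\nabla p(z_0)\mapsto\nabla p(\xi_i)$ is a well-defined linear isometry from the subspace $\{\nabla p(z_0):p\in\mathcal V\}$ into $\R^n$. Extend it by zero on the orthogonal complement, and call the resulting contraction $R_i:\R^{n+1}\to\R^n$.

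For $\zeta\in\R^{n+1}$ and $p\in\mathcal V$ we have $\nabla p(\xi_i)\cdot R_i\zeta=\nabla p(z_0)\cdot\zeta$. So the linear functional
\[
p\mapsto\nabla p(z_0)\cdot\zeta-\Theta^{-1}\sum_i\theta_i\nabla p(\xi_i)\cdot R_i\zeta
\]
vanishes on $\mathcal V$. It can therefore be written as $\sum_i\dot\theta_i\,p(\xi_i)+\dot\beta\,b(p)$, where $\dot\theta_i$ and $\dot\beta$ are linear in $\zeta$, and $\dot\beta=0$ if $\beta=0$. Together with \eqref{KKT} this gives
\begin{equation}\label{moved}
p(z_0+\zeta)=\sum_i(\theta_i+\dot\theta_i)\,p\big(\xi_i+\Theta^{-1}R_i\zeta\big)+(\beta+\dot\beta)\,b(p)+O(\|p\||\zeta|^2)
\end{equation}
for all $p\in\mathcal P$.

Apply \eqref{moved} to $p=p_\zeta-p_0$, where $p_\zeta$ is the optimal polynomial at $z_0+\zeta$. By Step~2, $\|p\|\to0$ as $\zeta\to0$. On $\R^n$ we have $p\ge v-p_0$. For small $\zeta$ the coefficients $\theta_i+\dot\theta_i$ are positive. Also $(\beta+\dot\beta)b(p)\ge0$, because $b(p_0)=0$ when $\beta>0$. With $c:=c(p_0)$ and $G_i:=cI-D^2v(\xi_i)\ge0$, and using $\Theta\ge1$, we obtain
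\begin{equation}\label{squeeze}
0\ge\hat v(z_0+\zeta)-p_0(z_0+\zeta)\ge-\frac12\sum_i\frac{\theta_i}{\Theta}\,G_iR_i\zeta\cdot R_i\zeta-o(|\zeta|^2).
\end{equation}

\step{4} \emph{Conclusion.} The numbers $c$ and the matrices $G_i$ are bounded independently of $z_0$. By \eqref{squeeze}, $\hat v$ is semiconcave and semiconvex in each of the half spaces $\{\pm\tau>0\}$. So it has a bounded Hessian there, and $\nabla\hat v(z_0)=\nabla p_0(z_0)$. Since $\hat v$ is even and $\partial_\tau\hat v=c\tau$, it extends to a function in $C^{1,1}_{\rm loc}(\R^{n+1})$.

By Step~1 and \eqref{coer}, we have $v(\xi)\le\hat v(\xi,\tau)\le v(\xi)+C_0\tau^2/2$ for $\xi\in\overline B$. Condition \eqref{S} follows from \eqref{pid} and the third conclusion of Step~2. This proves (i).

At a point $z_0$ where $\hat v$ is twice differentiable, \eqref{squeeze} gives
\[
cI\ge D^2\hat v(z_0)\ge\sum_i\frac{\theta_i}{\Theta}\big(cI-R_i^TG_iR_i\big).
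\]
Let $E$ be a hyperplane. The restriction of $R_i$ to $E$ is a contraction between spaces of dimension $n$. By the min-max principle, the ordered eigenvalues of $(R_i^TG_iR_i)|_E$ do not exceed those of $G_i$. Hence there are isometries $O_i:E\to\R^n$ such that
\begin{equation}\label{average}
D^2\hat v(z_0)|_E\ge\sum_i\frac{\theta_i}{\Theta}\,O_i^TD^2v(\xi_i)O_i .
\end{equation}
Since $\Gamma$ is convex, (ii) follows.

Finally, let $\xi_0\in B_{2\varrho}(\xi_*)$ and $0<|\tau_0|<\varrho/2$. By \eqref{M}, the polynomial tangent to $v$ at $\xi_0$ with a suitable $c=C(n,\varrho,M)$ is admissible. By \eqref{coer}, $c(p_0)\le C(n,\varrho,M)$. As $\Delta\hat v\ge0$, this bounds $|D^2\hat v(z_0)|$. With $p=|z-\xi_0|^2$, identity \eqref{KKT} gives $\sum_i\theta_i|\xi_i-\xi_0|^2\le\tau_0^2<\varrho^2/4$. So the points $\xi_i\in B_{3\varrho}(\xi_*)$ carry at least $3/4$ of the total weight. By \eqref{average}, \eqref{M}, and the concavity of $\omega$, we get $\omega(D^2\hat v(z_0))\ge\frac34M^{-1/(n-2)}$. This proves (iii).
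\end{proof}

\begin{corollary}\label{smooth}
Let $v$ be as in Theorem~\ref{index}. There are smooth functions $f_j$ on the closure of $\widehat B$, even in $\tau$ and satisfying \eqref{S}, such that $f_j\to v$ uniformly on $\overline B$, $D^2f_j\in\C$, and $\omega(D^2f_j)>0$. Moreover,
\begin{equation}\label{local}
|D^2f_j|\le2C_1,\qquad\omega(D^2f_j)\ge1/C_1\qquad\text{in }U\times(0,\varrho/4).
\end{equation}
\end{corollary}

\begin{proof}
Let $\delta>0$ be small, and let $f:=\hat v*\eta_\varepsilon+\delta(q+1)$, with $\eta_\varepsilon$ a radial mollifier. For small $\varepsilon$ the function $e:=f-z\cdot\nabla f$ is positive on $\partial\widehat B$, because $\hat v$ is $C^1$ and satisfies \eqref{S}. For large $k$ the function
\[
\psi_k(z):=\frac{|z|^k}{k-1}\,e\Big(\frac z{|z|}\Big)
\]
is convex, since $e^{1/k}\to1$ in $C^2(\partial\widehat B)$. The sum $f+\psi_k$ satisfies \eqref{S}. As $k\to\infty$, we have $\psi_k\to0$ uniformly, and also in $C^2$ on compact subsets of $\widehat B$.

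Cut $\psi_k$ off near the origin to make it smooth. For large $k$ the error in the Hessian is absorbed by the term $\delta I$. Now choose $\delta$, $\varepsilon$, and $k$ in this order, and use the convexity of $\C$ and the concavity of $\omega$.
\end{proof}

\section{Proof of Theorem~\ref{second}}\label{s4}

We denote by $\sigma_n''(A)[N]$ the second derivative of $\sigma_n(A+tN)$ at $t=0$. For $A\in\Gamma_n^{n+1}$ the next lemma follows from G\aa rding's theory. The point is that it remains true in $\C$, where $\sigma_n(A)$ may be negative.

\begin{lemma}\label{algebra}
Let $A\in\C$ with $\omega(A)>0$. Then $T_{n-2}(A)>0$, and $\sigma_n''(A)[N]<0$ for every symmetric $N\ne0$ with $T_{n-2}(A):N=0$.
\end{lemma}

\begin{proof}
Let $A$ be diagonal, with entries $w_1\ge\dots\ge w_{n+1}$. For $i\ne j$ let $a_{ij}$ be $\sigma_{n-2}$ of the entries other than $w_i$ and $w_j$, and set $a_{ii}:=0$. Then $a_{ij}>0$ for $i\ne j$, and
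\[
\sigma_n''(A)[N]=\sum_{i,j}a_{ij}\big(N_{ii}N_{jj}-N_{ij}^2\big),\qquad\sum_ja_{ij}=2\,T_{n-2}(A)_{ii}.
\]
Thus $T_{n-2}(A)>0$. The constraint on $N$ says that its diagonal is $a$-orthogonal to the vector $(1,\dots,1)$, on which the form $a$ is positive. So it suffices to prove that $a$ has signature $(1,n)$.

By (b), $w_n+w_{n+1}\ge0$. Since $a_{12}>0$, it follows that $w_n>0$. Write
\[
w:=w_{n+1},\qquad\mu_i:=1/w_i\quad(i\le n),\qquad s:=\sum_{i\le n}\mu_i.
\]
The condition $A|_{e_i^\perp}\in\Gamma$ gives
\begin{equation}\label{ti}
1+w(s-\mu_i)\ge0\qquad\text{for }i\le n.
\end{equation}
In the variables $x_i:=\mu_iN_{ii}$, $i\le n$, and $y:=N_{n+1,n+1}$, the form $a$ is $w_1\cdots w_n$ times
\[
P_w(x)+2y\sum_i(s-\mu_i)x_i,\qquad P_w(x):=\sum_{i\ne j}\big(1+w(s-\mu_i-\mu_j)\big)x_ix_j .
\]
The variable $y$ appears linearly, with a nonzero coefficient. Hence $a$ has signature $(1,n)$ provided that $P_w$ is negative definite on $Y:=\{x:\sum_i(s-\mu_i)x_i=0\}$.

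Put $d_i:=1+ws-2w\mu_i$. On $Y$ we have $\sum_i\mu_ix_i=s\sum_ix_i$. Therefore, on $Y$,
\[
P_w(x)=(1-ws)\Big(\sum_ix_i\Big)^2-\sum_id_ix_i^2,\qquad\sum_id_ix_i=(1-ws)\sum_ix_i .
\]
Suppose first that $w\le-1/s$. Then $d_i>0$ by \eqref{ti}, and $\sum_id_i=n+(n-2)ws\le1-ws$. By the Cauchy--Schwarz inequality,
\[
(1-ws)\Big(\sum_ix_i\Big)^2=\frac{(\sum_id_ix_i)^2}{1-ws}\le\sum_id_ix_i^2 .
\]
The inequality is strict for $x\in Y\setminus\{0\}$, since such an $x$ is not a constant vector.

The value $w=-1/s$ always satisfies \eqref{ti}. It thus remains to show that $P_w$ is nonincreasing in $w$ on $Y$. Up to a positive factor, $\partial_wP_w$ is the Hessian of $\sigma_{n-1}$ at $(w_1,\dots,w_n)$, and $Y$ is the kernel of the differential of $\sigma_{n-1}$ at that point. So $\partial_wP_w\le0$ on $Y$, by the concavity of $\sigma_{n-1}^{1/(n-1)}$.
\end{proof}

Let $\widehat B_+:=\widehat B\cap\{\tau>0\}$.

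\begin{lemma}\label{bochner}
Let $f$ be smooth on the closure of $\widehat B$, let $\Phi\in H^2(\widehat B)$, and assume that both satisfy \eqref{S}. Let $v$ and $\varphi$ be their restrictions to $B$. Then
\[
\Q_v(\varphi)=-\int_{\widehat B_+}\tau\,\sigma_n''(D^2f)[D^2\Phi]\,dz .
\]
\end{lemma}

\begin{proof}
By density we may assume that $\Phi$ is smooth. Let $T:=T_{n-1}(D^2f)$. By (c),
\[
\tau\,T:D^2\Phi=\operatorname{div}(\tau T\nabla\Phi-\Phi T\nabla\tau).
\]
The flux of this field through the hemisphere is zero, because $z$ is an eigenvector of $T$ there and both $\Phi$ and $\tau$ satisfy \eqref{S}. Computing the flux through $B$ by (b), we find
\[
\int_{\widehat B_+}\tau\,T_{n-1}(D^2f):D^2\Phi\,dz=\int_B\varphi\,\sigma_{n-1}(D^2v)\,d\xi .
\]
Replace $f$ by $f+t\Phi$, differentiate at $t=0$, and use \eqref{parts}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{index}]
Let $f=f_j$ be as in Corollary~\ref{smooth}, and let $v_j\in\A_+$ be its restriction to $\overline B$. The operator $L:=\operatorname{div}(T_{n-2}(D^2f)\nabla\,\cdot\,)$ is uniformly elliptic and commutes with the reflection $\tau\mapsto-\tau$. Condition \eqref{S} is a self-adjoint Robin condition for $L$.

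The odd functions in the kernel of this boundary value problem are the multiples of $\tau$. Indeed, $\tau$ is in the kernel. If $\psi$ is another odd element, then $\psi/\tau$ is smooth and solves $\operatorname{div}(\tau^2T_{n-2}(D^2f)\nabla(\psi/\tau))=0$ with zero Neumann data. So it is constant.

Given $\varphi\in\A$, define
\[
\Phi_0(z):=\varphi(\xi)+\chi(|z|)\,e(z/|z|),\qquad e(z):=\varphi(\xi)-\xi\cdot\nabla\varphi(\xi),
\]
where $\chi$ is smooth, vanishes near $0$, and satisfies $\chi(1)=0$, $\chi'(1)=1$. Then $\Phi_0$ is an even extension of $\varphi$ that satisfies \eqref{S}. Assume that $\varphi$ lies in the subspace of $\A$, of codimension at most one, defined by
\[
\int_{\widehat B_+}\tau L\Phi_0\,dz=0 .
\]
By the Fredholm alternative there is an odd $\psi\in H^2(\widehat B)$ that satisfies \eqref{S} and $L\psi=-(\operatorname{sign}\tau)L\Phi_0$. The function $\Phi:=\Phi_0+\psi$ has trace $\varphi$ on $B$, and $T_{n-2}(D^2f):D^2\Phi=0$ a.e.\ in $\widehat B_+$.

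By Lemma~\ref{algebra}, $\sigma_n''(D^2f)[D^2\Phi]\le0$ in $\widehat B_+$. The matrices of $\C$ that satisfy \eqref{local} form a compact set. So in $U\times(0,\varrho/4)$ we even have $\sigma_n''(D^2f)[D^2\Phi]\le-c|D^2\Phi|^2$, with $c=c(n,\varrho,M)>0$. Lemma~\ref{bochner} yields
\[
\Q_{v_j}(\varphi)\ge c\int_{U\times(0,\varrho/4)}\tau|D^2\Phi|^2\,dz\ge c_0\|\varphi\|_U^2 .
\]
For the last inequality, subtract an affine function from $\Phi$ and apply Poincar\'e's inequality in $U\times(\varrho/8,\varrho/4)$. Then average over $t\in(\varrho/8,\varrho/4)$ the identity
\[
\Phi(\xi,0)=\Phi(\xi,t)-t\,\partial_\tau\Phi(\xi,t)+\int_0^t\tau\,\partial^2_\tau\Phi(\xi,\tau)\,d\tau .
\]
Thus $\Q_{v_j}-c_0\|\cdot\|_U^2$ has index at most one on $\A$. We conclude by Lemma~\ref{cont} and the density of $\A$ in $H^1(B)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{second}]
The statement is invariant under translations and dilations, so we assume that $\lambda=1$ and that $0$ is an interior point of $K$. Choose $U$ with $B_{4\varrho}(\xi_*)\subset B\setminus Z_{1/2}$, and let $1/2<s<1$.

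\step{1} Let $\chi\in C_c^\infty(B)$ satisfy $\chi=1$ near $Z_s$, and set
\[
v_{s,\varepsilon}:=\chi\,(v_s*\eta_\varepsilon)+(1-\chi)v_s+\delta_\varepsilon q .
\]
Since $v_s$ is smooth outside $Z_s$, Lemma~\ref{hodo} allows us to choose $\delta_\varepsilon\to0$ so that $v_{s,\varepsilon}\in\A_+$. These functions converge to $v_s$ in $W^{2,n-1}(B)$, and smoothly away from $Z_s$. For small $\varepsilon$ they satisfy \eqref{M} with $M$ independent of $s$.

By Theorem~\ref{index}, the form $\Q_{v_s}-c_0\|\cdot\|_U^2$ has index at most one on the Lipschitz functions on $\overline B$, with $c_0$ independent of $s$. Passing to the limit in \eqref{parts}, we also get, for Lipschitz $\varphi$,
\begin{equation}\label{Qvs}
\Q_{v_s}(v_s,\varphi)=-(n-1)\int_{Z_s}\varphi\,\sigma_{n-1}(D^2v_s)\,d\xi .
\end{equation}
If $\varphi\in X$ is Lipschitz and vanishes outside $K_s$, we regard it as a function of $\xi$ that vanishes on $Z_s$. Then $\Q(\varphi)=\Q_{v_s}(\varphi)$ by Lemma~\ref{hodo}. As $s$ varies, such functions are dense in $X$. Hence
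\begin{equation}\label{indX}
\Q-c_0\|\cdot\|_U^2\ \text{ has index at most one on }X.
\end{equation}

\step{2} \emph{Proof of \eqref{poincare}.} Let $\Psi:=\xi\cdot\nabla v_s$. This Lipschitz function equals $x\cdot\nabla u$ outside $Z_s$ and $h(\xi,s)$ in $Z_s$. The difference $\Psi-v_s$ equals $u$ outside $Z_s$ and is constant in $Z_s$. By Lemma~\ref{hodo} and Green's formula,
\begin{equation}\label{Qu}
\Q_{v_s}(\Psi-v_s,\varphi)=\int_{\partial K_s}\varphi|\nabla u|\dH-\int_{\partial K}\varphi\dH .
\end{equation}
For $r\theta\in Z_s$, the number $r^{n-1}\sigma_{n-1}(D^2v_s(r\theta))$ is the reciprocal of the Gauss curvature of $\partial K_s$ at $x(\theta,s)$. Polar coordinates therefore give
\[
\int_{Z_s}\Psi\,\sigma_{n-1}(D^2v_s)\,d\xi=\frac J2,\qquad J:=\int_{\partial K_s}(x\cdot\nabla u)\,|\nabla u|\dH>0 .
\]
Adding \eqref{Qvs} and \eqref{Qu}, and using $n\ge3$, we obtain
\[
\Q_{v_s}(\Psi)=-n|K|-\frac{n-3}{2}J\le-n|K|,\qquad
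\Q_{v_s}(\Psi,\varphi)=-\int_{\partial K}\varphi\dH\quad\text{if }\varphi=0\text{ on }Z_s .
\]
The form $\Q_{v_s}$ has index at most one, so it is nonnegative on the $\Q_{v_s}$-orthogonal complement of $\Psi$. This means that $\Q_{v_s}(\varphi)\ge-\Q_{v_s}(\Psi,\varphi)^2/|\Q_{v_s}(\Psi)|$. Inequality \eqref{poincare} follows by density.

\step{3} \emph{We claim that $\gamma_2>0$.} Otherwise $\Q\le0$ on the span of the harmonic extensions of the first two eigenfunctions of $\LL$. By \eqref{indX}, this span contains some $\varphi\ne0$ with $\|\varphi\|_U=0$. By analyticity, $\varphi=a\cdot\nabla u+b$ in $D$ for some $a\in\R^n$ and $b\in\R$.

Since $\Omega$ is convex, $\varphi$ vanishes continuously on $\partial\Omega$. Thus
\[
\rho(\theta,t)\,a\cdot\theta+b\to0\quad\text{as }t\to1,\qquad\text{for every }\theta.
\]
Taking $\theta\perp a$ gives $b=0$, so $a\ne0$. Almost every point of $\partial\Omega$ is touched by an interior ball, and we can choose one whose normal $\theta$ satisfies $a\cdot\theta\neq0$. Hopf's lemma at that point gives $h(\theta,1)-h(\theta,t)\le C(1-t)$, where $h(\cdot,1)$ is the support function of $\Omega$. As $h(\theta,\cdot)$ is convex, $\rho(\theta,t)=1/\partial_th\ge1/C$. This is a contradiction, and the claim is proved.

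The claim shows that $\Q$ is positive definite on a subspace of $X$ of codimension one, which is the second assertion of the theorem.

Finally, let $\varphi\ne0$ have zero mean on $\partial K$, and suppose that $\Q(\varphi)\le0$. Then $\varphi$ gives equality in \eqref{poincare}. By the Euler--Lagrange equation, $\varphi$ is harmonic and its trace lies in the kernel of $\LL$. Since $\gamma_2>0$, the trace is a first eigenfunction, and so it cannot have zero mean. This contradiction completes the proof.
\end{proof}

\section{Proofs of Theorems~\ref{main} and~\ref{stable}}\label{s5}

Fix $\alpha\in(0,1)$. Let $\mathcal M$ be the set of convex solutions $(K,\lambda)$, with $C^{2,\alpha}$ convergence of the boundaries. By \cite{HS,CT}, every bounded convex domain has a convex solution for large $\lambda$, so $\mathcal M\ne\emptyset$.

\begin{lemma}\label{compact}
For every $\lambda_0$ the set $\mathcal M\cap\{\lambda\le\lambda_0\}$ is compact. If $(K_j,\lambda_j)\in\mathcal M$ and $\lambda_j\to\infty$, then every limit point of $|K_j|$ is $0$ or $|\Omega|$.
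\end{lemma}

\begin{proof}
Let $(K_j,\lambda_j)\in\mathcal M$. Up to a subsequence, $K_j$ converges in the Hausdorff distance to a compact convex set $K$.

Assume that $\lambda_j\le\lambda_0$. Comparison with affine functions gives $\lambda_j\ge1/\operatorname{diam}\Omega$. By \eqref{rho} we have $|\nabla u_j|\le\lambda_0$. Hence $\operatorname{dist}(K,\partial\Omega)\ge1/\lambda_0$, and a subsequence of $u_j$ converges to a Lipschitz function $u$ that vanishes on $K$ and is positive and harmonic in $\Omega\setminus K$.

Suppose that $K$ has empty interior. Then it lies in a half hyperplane whose edge passes through some $x_0\in K$. Near $x_0$, the set $\Omega\setminus K$ contains a wedge of opening $3\pi/2$ with this edge. Comparison and the boundary Harnack principle in the wedge give $u(x_0+re)\ge cr^{2/3}$ along its bisector. This is impossible for a Lipschitz function.

So the sets $K_j$ contain a fixed ball, and their boundaries are uniformly Lipschitz. By \cite{Ca,DS} and \cite{KN}, they are bounded in $C^k$ for every $k$. The first assertion follows.

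Now assume only that $0<|K|<|\Omega|$, and pick a small ball $B'\Subset\Omega$ centered on $\partial K$. The distribution $\Delta u_j$ is $\lambda_j$ times the surface measure of $\partial K_j$, and $0\le u_j\le1$. Testing with a cut-off function gives $\lambda_j\mathcal H^{n-1}(\partial K_j\cap B')\le C$. These areas are bounded from below, so $\lambda_j$ is bounded.
\end{proof}

The next lemma is an infinitesimal form of the Minkowski addition of level sets used in \cite{CT,BS}.

\begin{lemma}\label{compare}
Let $(K,\lambda)$ be a solution, and let $(K',\lambda')$ be a convex solution with $K'\ne K$ and $\lambda'\le\lambda$. Assume that $K$ is convex or that $K\subset K'$. Let $h_{K'}$ be the support function of $K'$, and set $g:=\lambda(h_{K'}(\nu)-x\cdot\nu)$ on $\partial K$. Then $\LL g<0$ everywhere on $\partial K$.
\end{lemma}

\begin{proof}
Let $u'$ be the potential of $K'$. For $x\in D\cup\partial K$ with $\nabla u(x)\neq0$, Proposition~\ref{curv} defines smooth functions $y(x)$ and $c(x)>0$ by
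\[
u'(y)=u(x),\qquad\nabla u(x)=c\,\nabla u'(y).
\]
Let $\varphi:=(y-x)\cdot\nabla u$, and set $\varphi:=0$ where $\nabla u=0$. Then $\varphi$ is continuous, and $\varphi=g$ on $\partial K$.

Put $E:=Dy-cI$. Differentiating the first relation gives $E^T\nabla u=0$. Hence
\begin{equation}\label{gradphi}
\nabla\varphi=D^2u\,(y-x)+(c-1)\nabla u,\qquad\Delta\varphi=D^2u:E+\nabla c\cdot\nabla u .
\end{equation}
Differentiating the second relation gives
\[
D^2u=c^{-1}\nabla u\otimes\nabla c+c^2D^2u'+c\,D^2u'\,E .
\]
The trace of this identity is $\nabla c\cdot\nabla u=-c^2D^2u':E$. Contracting the identity with $E$, we then find
\[
\Delta\varphi=c\,\tr(E^TD^2u'\,E)\ge0 ,
\]
because the range of $E$ is tangent to the level set of $u'$. Equality holds only where $E=0$.

We next check that $\varphi$ is subharmonic in all of $D$ and tends to $0$ on $\partial\Omega$. If $K$ is convex, then $u$ has no critical points, $|\nabla u|\le\lambda$, and the sublevel sets of both $u$ and $u'$ converge to $\Omega$. Both claims follow.

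If $K\subset K'$, then $u\ge u'$, so $\varphi\ge0$. Hence $\varphi$ is subharmonic across the critical points of $u$ as well. For any fixed $y\in\Omega$ and small $t>0$, the maximum principle in a fixed collar of $\partial\Omega$ gives
\[
(1-u)(x+t(y-x))\ge(1-Ct)(1-u)(x),
\]
with $C$ independent of $y$. Letting $t\to0$, we get $\varphi\le C(1-u)$ in the collar.

If $\varphi$ were harmonic, then $Dy=cI$ on the connected set $\{\nabla u\ne0\}$. So $y$ would be a homothety or a translation that maps $\partial\Omega$ into itself. It would then be the identity, and $K=K'$. Thus $\varphi$ is not harmonic, and Hopf's lemma gives $\partial_\nu\tilde g>\partial_\nu\varphi$ on $\partial K$. By \eqref{bdry} and \eqref{gradphi},
\[
\partial_\nu\varphi+H\varphi=\lambda(\lambda/\lambda'-1)\ge0\qquad\text{on }\partial K .
\]
Therefore $\LL g<0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]

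\step{1} \emph{$\mathcal M$ is a one-dimensional manifold.} Let $(K,\lambda)\in\mathcal M$. For small $\eta\in C^{2,\alpha}(\partial K)$ let $u_\eta$ be the potential of the set bounded by $\{x+\eta(x)\nu(x)\}$. The map
\[
(\eta,\lambda')\mapsto|\nabla u_\eta|(x+\eta\nu)-\lambda'\in C^{1,\alpha}(\partial K)
\]
is of class $C^1$. This is seen by pulling back with diffeomorphisms supported near $\partial K$ and using Schauder estimates. The shape derivative of $u_\eta$ is $-\lambda\tilde\eta$. So by \eqref{bdry} the differential of the map at $(0,\lambda)$ is
\[
(\eta,\dot\lambda)\mapsto\lambda\LL\eta-\dot\lambda .
\]
The operator $\LL$ is Fredholm of index zero. By Theorem~\ref{second}, $\gamma_2>0$. Hence either $\LL$ is invertible, or its kernel is spanned by a positive function. In the second case the constants are not in its range. In both cases the differential is onto, with a one-dimensional kernel.

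By the implicit function theorem, the solutions near $(K,\lambda)$ form a $C^1$ curve. They are convex by Proposition~\ref{curv}. The tangent vectors to $\mathcal M$ satisfy
\begin{equation}\label{tangent}
\lambda\LL\eta=\dot\lambda,\qquad\lambda\,\Q(\tilde\eta)=\dot\lambda\int_{\partial K}\eta\dH .
\end{equation}
In particular, $(K,\lambda)$ is a critical point of the function $\lambda:\mathcal M\to\R$ if and only if $\gamma_1=0$.

\step{2} \emph{The function $\lambda$ has at most one critical point.} Suppose that $(K,\lambda)$ and $(K',\lambda')$ are distinct critical points, with $\lambda'\le\lambda$. By Lemma~\ref{compare} there is $g$ with $\LL g<0$ on $\partial K$. This is impossible, because the range of $\LL$ is orthogonal to the positive function in its kernel.

By Lemma~\ref{compact}, $\lambda$ attains a minimum on every component of $\mathcal M$. Hence $\mathcal M$ is connected, and $\lambda$ has exactly one critical point, which is its minimum.

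\step{3} \emph{Conclusion.} The derivative of $|K|$ along a tangent vector is $\int_{\partial K}\eta\dH$. If it vanishes, then $\Q(\tilde\eta)=0$ by \eqref{tangent}. Theorem~\ref{second} then gives $\eta=0$, and so $\dot\lambda=0$. Thus $m=|K|$ is a global $C^1$ coordinate on $\mathcal M$, and its range is an open interval. By Lemma~\ref{compact}, $\lambda\to\infty$ at both ends, and the interval is $(0,|\Omega|)$.

Let $m_*$ be the critical point. Then $\lambda'(m)$ has the sign of $m-m_*$. Normalize the tangent vector by $\int_{\partial K}\eta\dH=1$. By \eqref{tangent}, $\Q(\tilde\eta)=\lambda'(m)/\lambda$, and $\tilde\eta$ is $\Q$-orthogonal to the hyperplane of functions with zero mean on $\partial K$. On that hyperplane $\Q$ is positive definite, by Theorem~\ref{second}. This proves (i)--(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stable}]
For $m$ close to $|\Omega|$, the set $K$ lies in the interior of the convex set $K(m)$. Decrease $m$ until the first value $m_0$ at which the two boundaries touch. Such a value exists, since $K$ has positive volume. The potential of $K$ is at least that of $K(m_0)$. By Hopf's lemma at a touching point, either $K=K(m_0)$ or $\lambda>\lambda(m_0)$.

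In both cases $\lambda\ge\lambda(m_0)\ge\Lambda$. Hence $m_0\le|K_\lambda^+|$, and so $K\subset K_\lambda^+$. If $\lambda=\Lambda$, only the first case is possible, and $m_0=m_*$.

Finally, suppose that $K\ne K^+_\lambda$. Lemma~\ref{compare} with $K'=K_\lambda^+$ gives $g\ge0$ with $\LL g<0$. In particular $g\not\equiv0$, and therefore $\Q(\tilde g)=\int_{\partial K}g\,\LL g\dH<0$.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Proposition~\ref{curv} for $t=0$]
The computation below is of the type used by Gleason and Wolff \cite{GW}.

By \cite{Le}, formula \eqref{rho} holds for $0<t<1$, and so $|\nabla u|<\lambda$ in $D$. Hopf's lemma for the subharmonic function $|\nabla u|^2$, together with \eqref{bdry}, gives $H>0$ on $\partial K$.

Label the eigenvalues of $D^2u$ as $\mu_n<0\le\mu_1\le\dots\le\mu_{n-1}$. The eigenvalue $\mu_n$ is simple up to $\partial K$, so it has locally a smooth unit eigenvector field $e_n(x)$. We know that $\mu_1>0$ in $D$, and by \eqref{bdry} we must show that $\mu_1>0$ on $\partial K$.

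Fix a point $x_1\in D$ near $\partial K$, and use coordinates in which $D^2u(x_1)$ is diagonal. Let $e(x)$ be a unit field orthogonal to $e_n(x)$, with $e(x_1)=e_1$. The function $f:=D^2u\,e\cdot e$ touches $\mu_1$ from above at $x_1$.

Put $d:=\mu_1-\mu_n$. At $x_1$, orthogonality forces $\partial_ke\cdot e_n=u_{1nk}/d$. The numbers $a_{jk}:=\partial_ke\cdot e_j$, for $2\le j\le n-1$, can be chosen freely. At $x_1$ we have $\partial_kf=u_{11k}$ and
\[
\Delta f=\frac2d\sum_{k=1}^nu_{1nk}^2+\sum_{j=2}^{n-1}\sum_{k=1}^n\big(4u_{1jk}a_{jk}+2(\mu_j-\mu_1)a_{jk}^2\big).
\]
Choose $a_{jn}=-u_{1jn}/d$, $a_{jj}=u_{1nn}/d$, and $a_{jk}=0$ otherwise. Since $\sum_{j=2}^{n-1}(\mu_j-\mu_1)\le d$ and $\Delta u_1=0$, we obtain
\[
\Delta f\le\frac2d\,u_{11n}^2+\frac4d\,u_{1nn}\Big(u_{1nn}+\sum_{j=2}^{n-1}u_{1jj}\Big)=\frac2d\,u_{11n}^2-\frac4d\,u_{1nn}u_{111}\le C|\nabla f| .
\]
Thus $\Delta\mu_1\le C|\nabla\mu_1|$ in the viscosity sense near $\partial K$. By Hopf's lemma, $\mu_1(x_0+t\nu)\ge ct$ for every $x_0\in\partial K$ and small $t>0$.

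Suppose now that a principal direction $e$ at $x_0\in\partial K$ has zero curvature. Then $D^2u\,e=0$ at $x_0$, by \eqref{bdry}. Differentiating $|\nabla u|^2=\lambda^2$ twice along $\partial K$ in the direction $e$ gives $u_{ee\nu}(x_0)=0$. The function $f$ constructed as above at $x_0$ then satisfies $f(x_0)=\partial_\nu f(x_0)=0$. Hence $\mu_1(x_0+t\nu)\le f(x_0+t\nu)=O(t^2)$, a contradiction.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Ac} A. Acker, Uniqueness and monotonicity of solutions for the interior Bernoulli free boundary problem in the convex, $n$-dimensional case, \emph{Nonlinear Anal.} 13 (1989).
\bibitem{AC} H. W. Alt, L. A. Caffarelli, Existence and regularity for a minimum problem with free boundary, \emph{J. Reine Angew. Math.} 325 (1981).
\bibitem{ALL} O. Alvarez, J.-M. Lasry, P.-L. Lions, Convex viscosity solutions and state constraints, \emph{J. Math. Pures Appl.} 76 (1997).
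\bibitem{Be} A. Beurling, On free-boundary problems for the Laplace equation, in \emph{Seminars on Analytic Functions} I, Institute for Advanced Study, Princeton, 1957.
\bibitem{BS} C. Bianchini, P. Salani, Concavity properties for elliptic free boundary problems, \emph{Nonlinear Anal.} 71 (2009).
\bibitem{Ca} L. A. Caffarelli, A Harnack inequality approach to the regularity of free boundaries, Part I, \emph{Rev. Mat. Iberoamericana} 3 (1987).
\bibitem{CJK} L. A. Caffarelli, D. Jerison, C. E. Kenig, Global energy minimizers for free boundary problems and full regularity in three dimensions, \emph{Contemp. Math.} 350 (2004).
\bibitem{CNS} L. A. Caffarelli, L. Nirenberg, J. Spruck, The Dirichlet problem for nonlinear second order elliptic equations III, \emph{Acta Math.} 155 (1985).
\bibitem{CT} P. Cardaliaguet, R. Tahraoui, Some uniqueness results for Bernoulli interior free-boundary problems in convex domains, \emph{Electron. J. Differential Equations} 2002, No. 102.
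\bibitem{CLN} S. S. Chern, H. I. Levine, L. Nirenberg, Intrinsic norms on a complex manifold, in \emph{Global Analysis}, Univ. Tokyo Press, 1969.
\bibitem{Co} A. Colesanti, From the Brunn--Minkowski inequality to a class of Poincar\'e-type inequalities, \emph{Commun. Contemp. Math.} 10 (2008).
\bibitem{DS} D. De Silva, Free boundary regularity for a problem with right hand side, \emph{Interfaces Free Bound.} 13 (2011).
\bibitem{Fe} X. Fern\'andez-Real, Overview and recent progress on the classical Bernoulli free boundary problem, arXiv:2611.26636.
\bibitem{FR} M. Flucher, M. Rumpf, Bernoulli's free-boundary problem, qualitative theory and numerical approximation, \emph{J. Reine Angew. Math.} 486 (1997).
\bibitem{FLM} I. Fonseca, G. Leoni, M. G. Mora, A second order minimality condition for a free-boundary problem, arXiv preprint, May 2016.
\bibitem{Ga} L. G\aa rding, An inequality for hyperbolic polynomials, \emph{J. Math. Mech.} 8 (1959).
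\bibitem{GW} S. Gleason, T. Wolff, Lewy's harmonic gradient maps in higher dimensions, \emph{Comm. Partial Differential Equations} 16 (1991).
\bibitem{GMTZ} P. Guan, X.-N. Ma, N. Trudinger, X. Zhu, A form of Alexandrov--Fenchel inequality, \emph{Pure Appl. Math. Q.} 6 (2010).
\bibitem{HO} A. Henrot, M. Onodera, Hyperbolic solutions to Bernoulli's free boundary problem, \emph{Arch. Ration. Mech. Anal.} 240 (2021).
\bibitem{HS} A. Henrot, H. Shahgholian, Existence of classical solutions to a free boundary problem for the $p$-Laplace operator II: the interior convex case, \emph{Indiana Univ. Math. J.} 49 (2000).
\bibitem{KN} D. Kinderlehrer, L. Nirenberg, Regularity in free boundary problems, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 4 (1977).
\bibitem{KM} A. V. Kolesnikov, E. Milman, Poincar\'e and Brunn--Minkowski inequalities on the boundary of weighted Riemannian manifolds, \emph{Amer. J. Math.} 140 (2018).
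\bibitem{Le} J. L. Lewis, Capacitary functions in convex rings, \emph{Arch. Rational Mech. Anal.} 66 (1977).
\bibitem{MW} W. H. Meeks III, B. White, Minimal surfaces bounded by convex curves in parallel planes, \emph{Comment. Math. Helv.} 66 (1991).
\bibitem{Re} R. C. Reilly, On the Hessian of a function and the curvatures of its graph, \emph{Michigan Math. J.} 20 (1973).
\bibitem{SvH} Y. Shenfeld, R. van Handel, Mixed volumes and the Bochner method, \emph{Proc. Amer. Math. Soc.} 147 (2019).
\bibitem{Sz} G. Sz\'ekelyhidi, Fully non-linear elliptic equations on compact Hermitian manifolds, \emph{J. Differential Geom.} 109 (2018).
\bibitem{Xi} J. Xiao, Hodge-index type inequalities, hyperbolic polynomials, and complex Hessian equations, \emph{Int. Math. Res. Not.} (2021).
\end{thebibliography}

\end{document}
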